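\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\title{On the turbulent regime of the damped-driven KdV equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We study the KdV equation with small viscosity and a force,
\[u_t+u_{xxx}-6uu_x=\epsilon u_{xx}+\eta(t,x),\quad x\in\mathbb{R}/\mathbb{Z},\quad \int u\,dx=0,\]
where $\eta$ is white in time, smooth in space and independent of $\epsilon$. For every initial datum, after a time of order $\epsilon^{-2/3}$, the mean value of $\|u\|_{H^m}^2$ is bounded from above and from below by constant multiples of $\epsilon^{-(m+2)/3}$, $0\le m\le2$. So the energy is of order $\epsilon^{-2/3}$, and it dissipates at wave numbers of order $\epsilon^{-1/6}$. Without the force, every solution satisfies the sharp bound $\|u(t)\|_{L^2}\le C/(\epsilon t)$ with an absolute constant $C$. The proofs use a Lyapunov function built from the heat trace of a modified Lax operator.
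\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The averaging theory for perturbed KdV equations was developed in \cite{KP,K10} for random perturbations and in \cite{H13,H15} for deterministic ones. See the survey \cite{HK}, and \cite{H26} for recent progress in the Hamiltonian case. This theory follows solutions of size of order one. Its constants depend on that size through the nonlinear Fourier transform, whose behavior on large functions is poorly understood \cite[Section 3.4]{HK}. The damped-driven KdV equation is also a model for turbulence \cite{K07}, and averaging leaves open the first question about such a model: how large and how oscillatory are the solutions when the force, or the initial datum, is strong compared with the damping?

Here we answer this question for the viscous perturbation, with matching upper and lower bounds and with no exceptional set of initial data. The equation is
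\begin{equation}\label{eq}
u_t+u_{xxx}-6uu_x=\epsilon\big(u_{xx}+f(u(\cdot))\big)+\sigma\eta(t,x),\quad x\in\T=\mathbb{R}/\mathbb{Z},\quad\int_{\T}u\,dx=0,
\end{equation}
where $0<\epsilon\le1$ and $\sigma\ge0$. Let $e_k=\sqrt2\cos2\pi kx$ for $k>0$ and $e_k=\sqrt2\sin2\pi kx$ for $k<0$. We write $H^m$ for the space of real functions $u=\sum u_ke_k$ with finite norm $\|u\|_m^2=\sum|2\pi k|^{2m}u_k^2$, and $|\cdot|_q$ for the $L^q$-norm. The force is
\[\eta=\frac{\partial}{\partial t}\sum_{k\ne0}b_k\xi_k(t)e_k(x),\qquad 0<B_m:=\sum|2\pi k|^{2m}b_k^2<\infty\quad\forall\,m,\]
where the $\xi_k$ are independent standard Wiener processes. No non-degeneracy is required. We work under the following condition, in which $c_*>0$ is an absolute constant, fixed in Section 2.

\smallskip
\noindent{\bf Assumption A}: {\it Either $f=0$, or else $\sigma=0$, the function $f(u)$ has zero mean, and for some $M\ge0$
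\[|f(u)|_\infty\le M+c_*\|u\|_0^2\quad\text{for all smooth }u.\]}

If $f=0$, we put $M=0$. In this case each smooth initial datum defines a unique global smooth solution, whose Sobolev norms have finite moments on bounded time intervals. Smooth stationary solutions exist as well (see \cite[Section 1]{KP}). If $f\ne0$, our statements apply to any smooth solution, as long as it exists.

For a functional $g$ and a solution $u$ we denote
\[\av{g}=\frac1T\int_{t_0}^{t_0+T}\E\,g(u(t))\,dt.\]
Let $h\ge1$. We consider two situations, both with $f=0$.

\smallskip
(F) \emph{Forced turbulence.} Here $\sigma^2=\epsilon h^3$, the smooth initial datum is arbitrary, $t_0\ge(\epsilon h)^{-1}$ and $T\ge T_*(\epsilon h)^{-1}$.

(D) \emph{Decaying turbulence.} Here $\sigma=0$, $u(0)=h\phi$ with a fixed smooth $\phi\ne0$, $t_0=0$ and $T=T_*(\epsilon h)^{-1}$.
\smallskip

Our main result is the next theorem.

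\begin{theorem}\label{main}
There is $T_*\ge1$ such that the following holds in the cases \emph{(F)} and \emph{(D)}.

(i) For $0\le m\le2$,
\[\av{\|u\|_m^2}\asymp h^{m+2}.\]
The lower bound holds for every $m\ge0$.

(ii) Let $\Pi_K$ be the projection to the modes $K^{-1}\sqrt h\le|k|\le K\sqrt h$. Then
\[\av{\|u-\Pi_Ku\|_1^2}\le CK^{-2}\av{\|u\|_1^2}\quad\text{for all }K\ge1.\]

(iii) For $0<q\le4$ and $h^{-1/2}\le\ell\le1$,
\[\av{|u|_q^q}\asymp h^q,\qquad S_q(\ell):=\frac1\ell\int_0^\ell\av{|u(\cdot+r)-u|_q^q}\,dr\asymp h^q.\]

(iv) In the case \emph{(F)}, every stationary solution satisfies, for $0\le\ell\le1$,
\[\E\int_{\T}\big(u(x+\ell)-u(x)\big)^3dx=\sigma^2\big(B_0\ell+O(\ell^3+h^{-1/2})\big).\]
The number $T_*$ and all constants depend only on $B_0,B_1$ in the case \emph{(F)} and only on $\phi$ in the case \emph{(D)}, apart from a dependence on $m$ in (i) and on $q$ in (iii).
\end{theorem}

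A force of order one, $\sigma=1$, corresponds to $h=\epsilon^{-1/3}$. Then the energy is of order $\epsilon^{-2/3}$, whereas the energy balance alone bounds it only by $\epsilon^{-1}$. The dissipation takes place at wave numbers of order $\epsilon^{-1/6}$, and these carry a fixed fraction of the energy. In the range $\epsilon^{1/6}\ll\ell\ll1$ an analogue of Kolmogorov's $4/5$-law holds, while the order of the absolute structure functions does not depend on $\ell$.

The upper bounds rest on the fact that solutions forget the size of their initial data. For deterministic perturbations this takes the following form.

\begin{theorem}\label{univ}
Let $\sigma=0$ and let Assumption A hold.

(i) With an absolute constant $C$, every solution of \eqref{eq} satisfies
\[\|u(t)\|_0+\|u(t)\|_1^{2/3}\le C\Big(1+\sqrt M+\frac1{\epsilon t}\Big),\quad t>0.\]
If $f=0$, then $\|u(t)\|_0\le C/(\epsilon t)$ for all $t>0$.

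(ii) If, in addition, $f$ maps bounded subsets of each $H^m$, $m\in\mathbb{N}$, to bounded subsets of $H^m$, then $\|u(t)\|_p\le C(p,f)$ for all $p\in\mathbb{N}$ and $t\ge2/\epsilon$, uniformly in $\epsilon$ and in the initial datum.
\end{theorem}

\begin{remark}
1) The rate $1/(\epsilon t)$ is sharp, see subsection 3.1. Assertion (ii) of Theorem \ref{univ} is an a priori bound of the kind assumed in \cite{H15}, but here it holds on an infinite time interval with a constant independent of the datum. It allows linear instabilities of any strength on finitely many modes.

2) The KdV actions satisfy $\|u\|_0^2=4\pi\sum jI_j(u)$, see \cite{HK}. As our estimates are uniform in $\epsilon$, they also apply in the regime of averaging. In the scaling $\sigma=a\sqrt\epsilon$ of \cite{KP,K10}, with $a\ge1$, stationary solutions have $\E\sum jI_j\asymp a^{4/3}$. For the linearized equation the order is $a^2$.

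3) We do not prove the upper bound in Theorem \ref{main}(i) for $m>2$.
\end{remark}

Two-sided estimates of this type are known for the Burgers equation \cite{Bi,Bo,BK}. There, for a force of order one, the energy is of order one and the dissipative wave number is $\epsilon^{-1}$. Those proofs rely on the maximum principle and on Oleinik's inequality, both of which are destroyed by the term $u_{xxx}$. For nonlinear Schr\"odinger equations, power-law bounds with different upper and lower exponents were found in \cite{K99}. We know of no earlier determination of the exponents for KdV. In Section 4 we find the order of the energy in the whole range between the Burgers regime and the regime of \cite{KP}.

Our substitute for the maximum principle is the functional
\[\log\operatorname{tr}\exp\Big(-\frac1h\big(-\partial_x^2+u-\mu\,\partial_x^{-1}u\big)\Big),\qquad\mu\asymp\epsilon.\]
For $\mu=0$ it is an integral of KdV which decreases under viscosity, but too slowly on functions without small scales. The term with $\mu$ accounts for the steepening of such functions and leads to a Riccati inequality. Spectral quantities have long been used to control KdV and its perturbations, e.g. in \cite{KM,KV}. The non-local correction is related to Kodama's transformation \cite{Ko} and to interaction identities as in \cite{T}. Lemma \ref{press} is in the spirit of the Falk--Bruch inequality \cite{FB}, and its proof starts from a computation of Li--Yau type \cite{LY}. To pass from the spectrum to Sobolev norms we use the Miura substitution \cite{Mi}. The derivation of lower bounds from upper ones follows \cite{Bo,BK}, and that of the $4/5$-law is standard, cf. \cite{BCPW}.

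Section 1 contains the inequalities for the Hill operator. In Section 2 we construct two Lyapunov functions and obtain the upper bounds. Theorems \ref{main} and \ref{univ} are proved in Section 3, and Section 4 treats a general dispersion coefficient.

\smallskip
\noindent{\bf Agreements.} Integrals without a domain are over $\T$, and a prime on a function of $x$ stands for $\partial_x$. For a function $y$ with zero mean, $\partial_x^{-1}y$ is its primitive with zero mean, so that $|\partial_x^{-1}y|_\infty\le\|y\|_0$. We write $a\asymp b$ if $cb\le a\le Cb$. The positive constants $c,C$ never depend on $\epsilon$ or $h$. Unless indicated otherwise, in Section 1 they are absolute. In Section 2 they depend only on $B_0,B_1$, and are absolute if $\sigma=0$.

\section{Preliminaries on the Hill operator}

We fix $h\ge1$ and put $\beta=1/h$. For a real function $w$ on $\T$ we denote by $L_w$ the operator $-\partial_x^2+w$ in $L^2(\T)$.

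\subsection{The heat trace}
Let $\lambda_j$ be the eigenvalues of $L_w$ and $\psi_j$ its real orthonormal eigenfunctions. We set
\[Z(w)=\sum_je^{-\beta\lambda_j},\qquad Y(w)=\log\frac{Z(w)}{Z(0)},\]
\[n=\frac1{Z(w)}\sum_je^{-\beta\lambda_j}\psi_j^2,\qquad P=\frac1{Z(w)}\sum_je^{-\beta\lambda_j}\big(\psi_j'^{\,2}-\psi_j\psi_j''\big).\]
Then $n$ is a positive probability density on $\T$, and $Z(0)\le C\sqrt h$.

By the Feynman--Kac formula, $e^{Y(w)}$ is the mean of $\exp(-\int_0^\beta w(\omega_t)dt)$ with respect to a fixed probability measure on loops $\omega$ in $\T$. Hence $Y$ is smooth on $C(\T)$, and its second differential is a variance. Together with the first-order perturbation formula this gives
\begin{equation}\label{dY}
dY(w)[y]=-\beta\int ny,\qquad0\le d^2Y(w)[y,y]\le\beta^2|y|_\infty^2.
\end{equation}
By convexity, $dY(0)[w]\le Y(w)\le dY(w)[w]$. Therefore
\begin{equation}\label{Ybd}
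Y(w)\ge0\quad\text{and}\quad h^2Y(w)^2\le\int nw^2,\qquad\text{if }\int w=0.
\end{equation}

Now let $w$ be smooth, and let $V(w)=-w'''+6ww'$ be the KdV vector field. The KdV flow preserves the spectrum of $L_w$, and $(\psi_j'^{\,2}-\psi_j\psi_j'')'=-w'\psi_j^2$. So
\begin{equation}\label{iso}
\int nV(w)=0,\qquad P'=-nw'.
\end{equation}
Differentiating twice the constant function $s\mapsto Y(w(\cdot+s))$ and using \eqref{dY}, we find that
\[D:=\int nw''\ge0.\]

\begin{lemma}\label{press}
There is an absolute constant $C_0\ge1$ such that for every smooth $w$
\[\int\frac{P^2}{n}\le C_0(D+h^2).\]
\end{lemma}

\begin{proof}
Let $K_t(x,y)$ be the kernel of $e^{-tL_w}$. It is smooth, symmetric and positive for $t>0$. For $0<t<\beta$ put
\[a_t=\partial_x\log K_t,\qquad A_t=\partial_xa_t,\qquad\pi_t=Z^{-1}K_tK_{\beta-t},\qquad Z=Z(w).\]
Then $\pi_t$ is a probability density on $\T^2$ with $x$-marginal $n$. The heat equation gives $\partial_t\log K_t=A_t+a_t^2-w$, and
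\[\partial_tA_t=A_t''+2a_tA_t'+2A_t^2-w'',\qquad\partial_t\pi_t=(2a_t\pi_t-\pi_t')'.\]
Integrating by parts in $x$, we obtain
\[\frac d{dt}\iint A_t\pi_t=2\iint A_t^2\pi_t-D.\]
We multiply this by $\chi(t)^2$, where $\chi(t)=\chi_0(t/\beta)$ with a fixed non-zero $\chi_0\in C_0^\infty(0,\frac12)$, and integrate by parts in $t$. Since $2|\chi\dot\chi A_t|\le\chi^2A_t^2+\dot\chi^2$, we get
\[\int_0^\beta\chi^2\Big(\iint A_t^2\pi_t\Big)dt\le D\int_0^\beta\chi^2dt+\int_0^\beta\dot\chi^2dt.\]
Hence for some $s\in(0,\beta/2)$,
\begin{equation}\label{goods}
\iint A_s^2\pi_s\le\Xi:=D+Ch^2.
\end{equation}

We have to transfer this bound to the time $\beta/2$. Let $\mathsf E$ be the expectation with respect to the probability density
\[Z^{-1}K_s(x,y)K_{\beta/2-s}(y,z)K_{\beta/2}(z,x)\]
on $\T^3$. Its marginals in $(x,y)$ and in $(x,z)$ are $\pi_s$ and $\pi_{\beta/2}$. Abbreviate
\[a=a_s(x,y),\quad A=A_s(x,y),\quad\bar a=a_{\beta/2}(x,z),\quad\bar A=A_{\beta/2}(x,z).\]
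Differentiating in $x$ the identity $K_{\beta/2}(x,z)=\int K_s(x,y)K_{\beta/2-s}(y,z)dy$, we see that
\begin{equation}\label{cond}
\bar a=\mathsf E[a\,|\,x,z],\qquad\bar A+\bar a^2=\mathsf E[A+a^2\,|\,x,z].
\end{equation}
In particular, $\bar A\ge\mathsf E[A\,|\,x,z]$. As $\partial_x\log\pi_{\beta/2}=2\bar a$, integration by parts in $x$ and \eqref{goods} give
\[2\,\mathsf E\bar a^4=-3\,\mathsf E\bar a^2\bar A\le-3\,\mathsf E\bar a^2A\le3(\mathsf E\bar a^4)^{1/2}\Xi^{1/2}.\]
So $\mathsf E\bar a^4\le\frac94\Xi$. The logarithmic $x$-derivative of the density on $\T^3$ is $a+\bar a$, and another integration by parts gives
\[\mathsf Ea^4=-\mathsf Ea^3\bar a-3\,\mathsf Ea^2A\le(\mathsf Ea^4)^{3/4}(\mathsf E\bar a^4)^{1/4}+3(\mathsf Ea^4)^{1/2}\Xi^{1/2}.\]
So $\mathsf Ea^4\le C\Xi$. Now \eqref{cond} implies that $\mathsf E\bar A^2\le C\Xi$.

Finally, expanding $K=K_{\beta/2}(x,z)$ in eigenfunctions, we have
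\[P(x)=Z^{-1}\int\big(K'^{\,2}-KK''\big)dz=-n(x)\,\mathsf E[\bar A\,|\,x].\]
Therefore $\int P^2/n\le\mathsf E\bar A^2\le C\Xi$.
\end{proof}

\subsection{Potentials with non-negative spectrum}
We denote
\[N_3(v)=\int\big(v'^{\,2}+|v|^3\big),\qquad N_4(v)=\int\big(v''^{\,2}+v^4\big),\qquad\mathcal H(v)=\int\big(\tfrac12v'^{\,2}+v^3\big).\]
The functional $\mathcal H$ is the KdV Hamiltonian. Viscosity decreases it at the rate $\int(v''^{\,2}+6vv'^{\,2})$, so it is essential that the constant $8$ in the next lemma exceeds $6$.

\begin{lemma}\label{pos}
Let $v$ be smooth and $L_v\ge0$. Then
\[\int\big(v''^{\,2}+8vv'^{\,2}\big)\ge0\qquad\text{and}\qquad N_3(v)\le13\,\mathcal H(v).\]
\end{lemma}

\begin{proof}
Let $\rho$ be the logarithmic derivative of the positive ground state, and $\lambda\ge0$ the lowest eigenvalue. Then $v=\rho'+\rho^2+\lambda$. We first prove the first inequality and the bound $\int v'^{\,2}\le4\mathcal H(v)$. Both are preserved when a positive constant is added to $v$, so we may take $\lambda=0$.

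Put $q=-\rho'$. Then $v=\rho^2-q$ and $q'=-2\rho q-v'$. For
\[\Phi=8qvv'-16\rho q^3-8\rho^3q^2\]
these relations give
\[\Phi'=8qvv''+8(q-v)v'^{\,2}+64\rho q^2v'+16q^4+120\rho^2q^3+32\rho^4q^2.\]
Completing the squares, we obtain
\[v''^{\,2}+8vv'^{\,2}+\Phi'=(v''+4qv)^2+8q(v'+4\rho q)^2+24\rho^2q^3+16\rho^4q^2.\]
The right-hand side is non-negative where $q>0$. Since $\int q=0$, this set is a union of open arcs, and $\Phi$ vanishes at their ends. So the integral of $v''^{\,2}+8vv'^{\,2}$ over $\{q>0\}$ is non-negative. On the complement $v\ge0$. This proves the first inequality.

Next, $v'=\rho''+2\rho\rho'$, and integration by parts gives
\[2\mathcal H(v)=\int\big(\rho''^{\,2}+10\rho^2\rho'^{\,2}+2\rho^6\big)\ge\tfrac12\int v'^{\,2}.\]

Now let $\lambda\ge0$ be arbitrary. Testing $L_v\ge0$ on $v_-=\max(-v,0)$, we get $\int v_-^3\le\int v'^{\,2}\le4\mathcal H(v)$. Hence $\int|v|^3=\int v^3+2\int v_-^3\le9\mathcal H(v)$, and the second inequality follows.
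\end{proof}

For $0<\theta\le\frac13$ we set
\[\mathcal D_\theta(u)=\int\big(\tfrac89u''^{\,2}+(6+3\theta)uu'^{\,2}+\theta u^4\big).\]

\begin{corollary}\label{coer}
Let $u,g$ be smooth and $L_{u+g}\ge0$. Then, with an absolute constant $c_1>0$,
\[\mathcal H(u)\ge c_1N_3(u)-CN_3(g),\qquad\mathcal D_\theta(u)\ge c(\theta)N_4(u)-C(\theta)N_4(g).\]
\end{corollary}

\begin{proof}
For $v=u+g$, Lemma \ref{pos} gives $\mathcal H(v)\ge\frac1{13}N_3(v)$ and $\mathcal D_\theta(v)\ge\int(\frac1{72}v''^{\,2}+\theta v^4)$. We write $\int uu'^{\,2}=-\frac12\int u^2u''$ and substitute $u=v-g$. By Young's inequality, for every $\alpha>0$,
\[|\mathcal H(u)-\mathcal H(v)|\le\alpha N_3(v)+C(\alpha)N_3(g),\quad|\mathcal D_\theta(u)-\mathcal D_\theta(v)|\le\alpha N_4(v)+C(\alpha)N_4(g).\]
It remains to take $\alpha$ small and to use that $N_j(u)\le8(N_j(v)+N_j(g))$.
\end{proof}

The heat trace supplies a suitable function $g$.

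\begin{lemma}\label{shift}
For every smooth $w$ with zero mean there is a smooth $g$ such that
\[L_{w+g}\ge0,\qquad N_j(g)\le Ch^je^{Y(w)},\quad j=3,4.\]
\end{lemma}

\begin{proof}
Take an even integer $R\ge4$ with $R\asymp\sqrt h$, and the arcs $\Delta_i=(\frac{i-1}R,\frac{i+1}R)$, $1\le i\le R$. Choose $\chi_i\in C_0^\infty(\Delta_i)$ with $\sum\chi_i^2=1$ and $|\partial_x^m\chi_i|\le CR^m$ for $m\le2$. Let $-\Lambda_i$ be the lowest Dirichlet eigenvalue of $L_w$ on $\Delta_i$, and $\Lambda_i^+=\max(\Lambda_i,0)$. The localization formula
\[\int\varphi L_w\varphi=\sum_i\int\chi_i\varphi\,L_w(\chi_i\varphi)-\sum_i\int\chi_i'^{\,2}\varphi^2\]
shows that $L_{w+g}\ge0$ for $g=Ch+\sum\Lambda_i^+\chi_i^2$. Each point lies in at most two arcs, so
\[N_j(g)\le\frac{Ch^j}R\sum_i(1+\beta\Lambda_i^+)^4\le Ch^j\Big(1+\frac1R\sum_ie^{\beta\Lambda_i}\Big).\]

Let $\varphi_i$ be the normalized Dirichlet ground states, extended by zero. Jensen's inequality for the spectral measure of $\varphi_i$ gives $e^{\beta\Lambda_i}\le\int\varphi_i\,e^{-\beta L_w}\varphi_i$. The functions $\varphi_i$ with $i$ of a given parity are orthonormal. Hence $\sum e^{\beta\Lambda_i}\le2Z(w)\le CRe^{Y(w)}$. As $Y(w)\ge0$, the lemma follows.
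\end{proof}

\section{Lyapunov functions}

In this section $u$ is a solution of \eqref{eq} with a non-random initial datum, Assumption~A holds, and $h\ge1$ is any number such that
\begin{equation}\label{hcond}
M\le h^2,\qquad\sigma^2\le\epsilon h^3.
\end{equation}
We use the slow time $\tau$ and the modified potential $w$, given by
\begin{equation}\label{defs}
\tau=\epsilon ht,\qquad w=u-\mu U,\qquad U=\partial_x^{-1}u,\qquad\mu=\kappa\epsilon.
\end{equation}
Three absolute constants are chosen in the following order. First, $\theta=\min(\frac13,\frac12c_1)$. Then $\kappa\le1/(9C_0)$ is taken so small that \eqref{coer2} below holds. Finally, $c_*\le\kappa/4$ is taken as small as is required in the proof of Lemma \ref{lemG}.

We will use several times the following consequence of the comparison principle for ordinary differential equations. If $\dot y\le C-c\max(y,0)^\alpha$ for $\tau\ge\tau_0$, where $\alpha>1$, then
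\begin{equation}\label{ode}
y(\tau)\le C'\big(1+(\tau-\tau_0)^{-1/(\alpha-1)}\big)\quad\text{and}\quad y(\tau)\le\max\big(y(\tau_0),C'\big),
\end{equation}
with $C'=C'(C,c,\alpha)$.

\subsection{The modified heat trace}
We abbreviate $Y=Y(w)$.

\begin{lemma}\label{lemY}
There is a continuous martingale $\mathfrak m$ with $d\langle\mathfrak m\rangle\le C\,d\tau$, vanishing if $\sigma=0$, such that
\begin{equation}\label{ric}
dY\le\Big(C-\kappa Y^2-\frac\kappa2h^{-2}\|u\|_0^2\Big)d\tau+d\mathfrak m.
\end{equation}
Moreover, $\E e^Y\le C$ for $\tau\ge\frac12$, and $\E e^Y\le Ce^{Y(w(0))}$ for all $\tau\ge0$.
\end{lemma}

\begin{proof}
We apply the operator $Q=1-\mu\partial_x^{-1}$ to \eqref{eq}. Since $w'=u'-\mu u$, we have $uu'=ww'+\mu Uw'+\mu u^2$. Also $\partial_x^{-1}(6uu')=3u^2-3\|u\|_0^2$. Hence
\[w_t=V(w)+\epsilon w''+3\mu\big(2Uw'+u^2+\|u\|_0^2\big)+\epsilon Qf+\sigma Q\eta.\]
By \eqref{iso}, $\int nUw'=\int uP$. So It\^o's formula, \eqref{dY} and \eqref{iso} show that the drift of $Y$ in the time $t$ equals
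\begin{multline}\label{drift}
-\beta\Big(\epsilon D+6\mu\int uP+3\mu\int nu^2+3\mu\|u\|_0^2\Big)\\
-\beta\epsilon\int nQf+\frac{\sigma^2}2\sum_kb_k^2\,d^2Y[Qe_k,Qe_k].
\end{multline}

We have $6|uP|\le nu^2+9P^2/n$, and by Lemma \ref{press},
\[9\mu\int P^2/n\le\epsilon(D+h^2).\]
Since $|U|_\infty\le\|u\|_0$, it follows from \eqref{Ybd} that $h^2Y^2\le2\int nu^2+2\|u\|_0^2$. Thus the expression in parentheses in \eqref{drift} is at least
\[2\mu\int nu^2+3\mu\|u\|_0^2-\epsilon h^2\ge\mu\big(h^2Y^2+\|u\|_0^2\big)-\epsilon h^2.\]
The term with $f$ is at most $2\beta\epsilon(h^2+c_*\|u\|_0^2)$. By \eqref{dY} and \eqref{hcond}, both the It\^o term and the rate of quadratic variation of $Y$ are at most $C\sigma^2\beta^2\le C\epsilon h$. Dividing by $\epsilon h$, we get \eqref{ric}.

In particular, $0\le Y\le Y(w(0))+C\tau+\mathfrak m$, so all exponential moments of $Y$ are finite. We apply It\^o's formula to $e^Y$ and take the expectation:
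\[\frac d{d\tau}\E e^Y\le C\,\E e^Y-\kappa\,\E Y^2e^Y.\]
The function $x\log^2x$ is convex for $x\ge1$. By Jensen's inequality, $y=\log\E e^Y$ satisfies $\dot y\le C-\kappa y^2$. Now \eqref{ode} completes the proof.
\end{proof}

\subsection{The modified Hamiltonian}
Let
\[\mathcal G(u)=\mathcal H(u)+\theta\epsilon\mathcal M(u),\qquad\mathcal M(u)=\int Uu^2.\]

\begin{lemma}\label{lemG}
We have
\begin{equation}\label{Gbd}
cN_3(u)-Ch^3e^Y\le\mathcal G(u)\le CN_3(u)\le C'N_4(u)^{3/4},
\end{equation}
and the drift of $\mathcal G(u)$ in the time $t$ is at most $\epsilon\big(Ch^4e^Y-cN_4(u)\big)$.
\end{lemma}

\begin{proof}
Let $g$ be the function given by Lemma \ref{shift} for the potential $w$, and put $\tilde g=g+\mu\|u\|_0$. Then $u+\tilde g\ge w+g$, so $L_{u+\tilde g}\ge0$. Moreover,
\[N_j(\tilde g)\le Ch^je^Y+C\kappa N_j(u),\quad j=3,4,\]
with an absolute constant $C$. If $\kappa$ is small enough, Corollary \ref{coer} yields, again with absolute constants,
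\begin{equation}\label{coer2}
\mathcal H(u)\ge\tfrac34c_1N_3(u)-Ch^3e^Y,\qquad\mathcal D_\theta(u)\ge c_2N_4(u)-Ch^4e^Y.
\end{equation}
Since $|\mathcal M(u)|\le\|u\|_0^3\le N_3(u)$ and $\|u\|_1^2\le\|u\|_0\|u\|_2$, the bounds \eqref{Gbd} follow.

To compute the drift, note that
\[d\mathcal H[y]=\int(3u^2-u'')y,\qquad d\mathcal M[y]=\int\big(u^2\partial_x^{-1}y+2Uuy\big),\]
and that $\partial_x^{-1}V(u)=3u^2-u''-3\|u\|_0^2$, $2uV(u)=(4u^3-2uu''+u'^{\,2})'$. Integrating by parts, we find
\begin{align*}
d\mathcal H[V(u)]&=0,&d\mathcal H[u'']&=-\int\big(u''^{\,2}+6uu'^{\,2}\big),\\
d\mathcal M[V(u)]&=-\int\big(u^4+3uu'^{\,2}\big)-3\|u\|_0^4,&d\mathcal M[u'']&=-2\int Uu'^{\,2}.
\end{align*}
Here
\[2\theta\epsilon\Big|\int Uu'^{\,2}\Big|\le2\theta\|u\|_0^2\|u\|_2\le3\theta\|u\|_0^4+\tfrac19\|u\|_2^2.\]
Consequently,
\[d\mathcal G[V(u)+\epsilon u'']\le-\epsilon\mathcal D_\theta(u)\le\epsilon\big(Ch^4e^Y-c_2N_4(u)\big).\]
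The term with $f$ satisfies, with an absolute constant $C$,
\[|d\mathcal G[\epsilon f]|\le C\epsilon|f|_\infty N_4(u)^{1/2}\le C\epsilon\big(h^2N_4(u)^{1/2}+c_*N_4(u)\big).\]
We require that $Cc_*\le c_2/2$. Finally, $|d^2\mathcal G[e_k,e_k]|\le(2\pi k)^2+C\|u\|_0$, so the It\^o term is at most $C\epsilon h^3(1+N_4(u)^{1/4})$. As $e^Y\ge1$, Young's inequality gives the assertion.
\end{proof}

\begin{proposition}\label{upper}
For every initial datum and all $\tau_1\ge\tau_0\ge1$,
\begin{equation}\label{up}
\E N_3(u)\big|_{\tau=\tau_0}\le Ch^3,\qquad\int_{\tau_0}^{\tau_1}\E N_4(u)\,d\tau\le Ch^4(1+\tau_1-\tau_0).
\end{equation}
If $u(0)=h\phi$, this holds for all $\tau_1\ge\tau_0\ge0$, with $C$ depending also on $\phi$.
\end{proposition}

\begin{proof}
Let $y=h^{-3}\E\,\mathcal G(u)$. By Lemmas \ref{lemY} and \ref{lemG}, for $\tau\ge\frac12$ we have
\begin{equation}\label{ydot}
\frac{dy}{d\tau}\le C-ch^{-4}\E N_4(u),\qquad ch^{-3}\E N_3(u)-C\le y\le C\big(h^{-4}\E N_4(u)\big)^{3/4}.
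\end{equation}
So \eqref{ode} applies with $\alpha=4/3$, and $|y|\le C$ for $\tau\ge1$. This gives the first bound in \eqref{up}. The second follows by integrating the differential inequality in \eqref{ydot}.

If $u(0)=h\phi$, then $Y(w(0))\le\beta|w(0)|_\infty\le2|\phi|_\infty$ and $y(0)\le C(\phi)$. Hence \eqref{ydot} holds for all $\tau\ge0$, and we use the second bound in \eqref{ode}.
\end{proof}

Since $\|u\|_0^3\le N_3(u)$, the first bound in \eqref{up} implies that $\E\|u\|_0^2\le Ch^2$. The constants do not depend on the initial datum, so these bounds hold also for stationary solutions.

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{univ}}
Given $t>0$, we take $h=1+\sqrt M+(\epsilon t)^{-1}$. Then \eqref{hcond} holds and $\epsilon ht\ge1$. So $N_3(u(t))\le Ch^3$ by Proposition \ref{upper}, which is the first bound in (i).

If $f=0$, this gives $\|u(t)\|_0\le C/(\epsilon t)$ for $\epsilon t\le1$. For $\epsilon t\ge1$ the norm decays exponentially in $\epsilon t$, because
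\begin{equation}\label{en}
\frac d{dt}\|u\|_0^2=-2\epsilon\|u\|_1^2\le-8\pi^2\epsilon\|u\|_0^2.
\end{equation}
This proves (i).

To see that the rate is sharp, let $u(0)=h\phi$ with $h\ge1$. By Proposition \ref{upper}, $\|u(t)\|_1^2\le Ch^3$ for all $t$. So by \eqref{en}, $\|u(t)\|_0\ge\frac12h\|\phi\|_0$ at the time $t=c/(\epsilon h)$.

For (ii) we use the conservation laws of KdV. They have the form $\mathcal J_m=\frac12\|u\|_m^2+J_{m-1}(u)$, where for $m\ge2$ the functional $J_{m-1}$ is a continuous polynomial on $H^{m-1}$ (see \cite{KaP}, or \cite[Section 4]{H15}). Put $s_m=2-1/m$, and assume that $\|u\|_{m-1}\le C$ for $\epsilon t\ge s_{m-1}$. For $m=2$ this is true by (i). Then $\|f(u)\|_{m-1}$, $J_{m-1}(u)$ and the norm of $dJ_{m-1}(u)$ on $H^{m-1}$ are bounded, and $\|u\|_m^2\le C\|u\|_{m+1}$. Therefore
\[\frac1\epsilon\frac{d\mathcal J_m}{dt}=d\mathcal J_m[u''+f(u)]\le-\|u\|_{m+1}^2+C\|u\|_{m+1}+C\le C'-c\max(\mathcal J_m,0)^2,\]
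with constants depending on $m$ and $f$. By \eqref{ode}, $\|u\|_m\le C(m,f)$ for $\epsilon t\ge s_m$. Induction in $m$ proves (ii).\qed

\subsection{Proof of Theorem \ref{main}, assertions (i) and (ii)}
In both cases \eqref{hcond} holds and $\epsilon hT\ge1$. So Proposition \ref{upper} gives
\begin{equation}\label{avup}
\av{\|u\|_0^2}\le Ch^2,\qquad\av{\|u\|_2^2+|u|_4^4}\le Ch^4.
\end{equation}
The upper bounds in (i) follow by interpolation. We claim that, if $T_*$ is large enough,
\begin{equation}\label{low}
\av{\|u\|_1^2}\ge ch^3.
\end{equation}

In the case (F), It\^o's formula gives
\[\E\|u(t_0+T)\|_0^2-\E\|u(t_0)\|_0^2+2\epsilon T\av{\|u\|_1^2}=\epsilon h^3B_0T.\]
The first term is at most $Ch^2$. Hence $2\av{\|u\|_1^2}\ge h^3(B_0-C/T_*)$.

In the case (D), Theorem \ref{univ} gives $\|u(T)\|_0\le Ch/T_*\le\frac12h\|\phi\|_0$. So by \eqref{en}, $2\epsilon T\av{\|u\|_1^2}\ge\frac34h^2\|\phi\|_0^2$, where $\epsilon T=T_*/h$. This proves \eqref{low}.

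Next, by \eqref{avup},
\[\av{\|u-\Pi_Ku\|_1^2}\le\frac{4\pi^2h}{K^2}\av{\|u\|_0^2}+\frac1{K^2h}\av{\|u\|_2^2}\le CK^{-2}h^3.\]
Together with \eqref{low} this is (ii). For a fixed large $K_0$ it follows that $\av{\|\Pi_{K_0}u\|_1^2}\ge ch^3$. All wave numbers in $\Pi_{K_0}u$ are of order $\sqrt h$. Therefore
\begin{equation}\label{band}
\av{\|\Pi_{K_0}u\|_m^2}\ge c(m)h^{m+2}\quad\text{for every }m\ge0,
\end{equation}
which gives the lower bounds in (i).

\subsection{Proof of assertions (iii) and (iv)}
By Parseval's identity,
\[S_2(\ell)=2\sum_k\Big(1-\frac{\sin2\pi k\ell}{2\pi k\ell}\Big)\av{u_k^2}.\]
All terms are non-negative. If $\ell\ge h^{-1/2}$, then $|k|\ell\ge1/K_0$ for the modes in $\Pi_{K_0}u$, and for these modes the factor in parentheses is bounded from below. So $S_2(\ell)\ge ch^2$ by \eqref{band}, while $S_4(\ell)\le Ch^4$ by \eqref{avup}.

If a non-negative function on a probability space has second moment at least $c$ and fourth moment at most $C$, then by H\"older's inequality its moment of each order $q\in(0,4]$ is bounded from above and from below. We apply this to $h^{-1}|u(x+r)-u(x)|$ and to $h^{-1}|u(x)|$, and obtain (iii).

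For (iv), let $\Sigma(\ell)$ be the third moment in the statement, and $\Gamma(\ell)=\E\int u(x)u(x+\ell)dx$. We apply It\^o's formula to $\int u(x)u(x+\ell)dx$ and take the expectation. All terms are integrable by \eqref{avup}. The dispersive terms cancel, and the nonlinear terms give $-d\Sigma/d\ell$. By stationarity,
\[\frac{d\Sigma}{d\ell}=2\epsilon\frac{d^2\Gamma}{d\ell^2}+\sigma^2\sum_kb_k^2\cos2\pi k\ell.\]
Both $\Sigma$ and $d\Gamma/d\ell$ vanish at $\ell=0$, so
\[\Sigma(\ell)=\sigma^2\sum_kb_k^2\frac{\sin2\pi k\ell}{2\pi k}+2\epsilon\frac{d\Gamma}{d\ell}.\]
The sum equals $B_0\ell+O(B_1\ell^3)$, and
\[\epsilon|d\Gamma/d\ell|\le\epsilon\,\E\|u\|_0\|u\|_1\le C\epsilon h^{5/2}=C\sigma^2h^{-1/2}.\]
This proves (iv), and with it Theorem \ref{main}.\qed

\section{On the transition to Burgers turbulence}

We now let the dispersion coefficient vary, and consider
\begin{equation}\label{gen}
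u_t+\delta u_{xxx}-6uu_x=\nu u_{xx}+\eta,\qquad0<\nu\le1,\quad0<\delta\le\nu^{-1/2}.
\end{equation}
The limiting case $\delta=0$ is the Burgers equation of \cite{Bo}. The case $\delta=\nu^{-1/2}$ is a rescaling of the equation studied in \cite{KP}.

\begin{theorem}
Every stationary solution of \eqref{gen} with zero mean satisfies
\[\E\|u\|_0^2\asymp\Big(1+\frac\delta\nu\Big)^{2/3},\]
with constants depending only on $B_0$ and $B_1$. In particular, the energy remains bounded as $\nu\to0$ if and only if $\delta=O(\nu)$.
\end{theorem}

\begin{proof}
The substitution $u(t,x)=\delta\,\tilde u(\delta t,x)$ transforms \eqref{gen} to \eqref{eq} with
\[f=0,\qquad\epsilon=\nu/\delta,\qquad\sigma^2=\delta^{-3}.\]

If $\delta\ge\nu$, then $\epsilon\le1$, and we are in the case (F) with $h=(\delta^2\nu)^{-1/3}\ge1$. By Theorem \ref{main}, $\E\|u\|_0^2\asymp\delta^2h^2=(\delta/\nu)^{2/3}$.

Now let $\delta<\nu$, so that $\epsilon>1$. The viscosity enters the proof of Lemma \ref{lemY} only through the term $\epsilon D$ in \eqref{drift}, and $\epsilon D\ge D$ since $D\ge0$. So this lemma holds for $\tilde u$ if $\epsilon$ is replaced by $1$ in \eqref{hcond} and \eqref{defs}. We take $h=1/\delta$. The uniform bound on $\E e^Y$ shows that $\E Y<\infty$ for a stationary solution. Taking the expectation in \eqref{ric}, we get $\E\|\tilde u\|_0^2\le Ch^2$, that is, $\E\|u\|_0^2\le C$.

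For the lower bound, note that the modes with $(2\pi k)^2\le2B_1/B_0$ contribute at least half of the sum $B_0$. So there is $k$ with $|k|\le C$ and $|b_k|\ge c$. We multiply \eqref{gen} by $e_k$, integrate over $[0,1]\times\T$ and move all $x$-derivatives to $e_k$. As $\delta<\nu\le1$, this gives
\[|b_k\xi_k(1)|\le\|u(0)\|_0+\|u(1)\|_0+C\int_0^1\big(\|u\|_0+\|u\|_0^2\big)dt.\]
Taking the expectation, we find $c\le\E\|u\|_0+\E\|u\|_0^2$. Hence $\E\|u\|_0^2\ge c'$.
\end{proof}

\end{document}
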